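\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\D}{\bar\nabla}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Convex solutions of the anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Huisken's convergence theorem to the anisotropic mean curvature flow. When the anisotropy is below a threshold depending only on the dimension, every closed strictly convex hypersurface shrinks to a point with the Wulff shape as its profile, and the shrinking Wulff shape is the only ancient solution with pinched curvatures. We also show that convergence to the Wulff shape fails for some smooth symmetric anisotropies, in every dimension $n\geq 2$.
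\end{abstract}

\section{Introduction}

This paper deals with closed convex hypersurfaces $M_t\subset\R^{n+1}$, $n\geq2$, whose speed depends on their orientation as well as on their curvature. The evolution is
\begin{equation}\label{flow}
\frac{\partial\varphi}{\partial t}=-F\nu,\qquad F=\tr\big(a(\nu)W\big),
\end{equation}
where $\nu$ is the outer normal, $W$ is the Weingarten operator, and $a(z)$ is a positive definite symmetric endomorphism of $T_z\Sn$ depending smoothly on $z$. The main example is the \emph{anisotropic mean curvature flow}, a standard model for interfaces in crystalline materials. It is determined by a surface tension $\gamma>0$, which is the support function of a smooth strictly convex body $\cW$ called the \emph{Wulff shape}, and by a mobility $m>0$. In this case $a=m(\D^2\gamma+\gamma I)$, with $\D$ the connection of $\Sn$. For the natural mobility $m=\gamma$, the family $\sqrt{-2nt}\,\partial\cW$ is a solution. It is \emph{ancient}, meaning that it exists for all sufficiently negative times.

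For $a=I$ we recover the mean curvature flow. Its convex solutions are described by the following results of Huisken \cite{Hu} and of Huisken and Sinestrari \cite{HS}, see also \cite{HH}.

\begin{thm}\label{iso}
Under the mean curvature flow, a closed strictly convex hypersurface of $\R^{n+1}$, $n\geq2$, contracts to a point and becomes spherical after rescaling. A closed convex ancient solution whose ratio of largest to smallest principal curvature is bounded consists of shrinking spheres.
\end{thm}

It is natural to ask whether this remains true for anisotropic flows, with the Wulff shape in place of the sphere. For curves the question is well understood. Gage \cite{Ga} proved convergence to the Wulff shape when $\gamma$ is symmetric, and general anisotropies were studied in \cite{GL,CZ,Y}. In higher dimensions, Caselles and Chambolle \cite{CC} constructed convex solutions for very general $\gamma$. Andrews \cite{A1} proved convergence to the Wulff shape for the volume preserving flow, using the monotonicity of the isoperimetric ratio, which is lost when the constraint is removed. For crystalline, hence nonsmooth, surface tensions in $\R^3$, Paolini and Pasquarelli \cite{PP} found unstable Wulff shapes. To our knowledge, for $n\geq 2$ the analogue of Theorem \ref{iso} has not been proved for any Wulff shape other than an ellipsoid, where it reduces to the isotropic case.

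We prove both parts of Theorem \ref{iso} for every flow \eqref{flow} with $\|a-I\|_{C^2}\leq\varepsilon_0(n)$, and we show that convergence to the Wulff shape can fail without such a restriction. The essential point in the positive result is that $\varepsilon_0$ depends neither on the initial hypersurface nor on the pinching constant. This does not follow from Theorem \ref{iso} by continuity, since the set of convex shapes is not compact. Near a cylinder, the terms which drive the mean curvature flow towards the sphere are of the same order as the errors produced by the anisotropy, and no analogue of Huisken's monotonicity formula is available.

Our strategy is taken from the work of Risa and Sinestrari \cite{RS} on ancient solutions of isotropic flows. One looks for a quantity which measures the distance from the model solution and is bounded as a consequence of pinching. If it also decays forward in time at a definite rate, it must vanish on an ancient solution. We apply this principle to the scale invariant integral
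\[
\int_{M_t} e^{\Lambda F\tr W^{-1}}F^n\,d\mu ,
\]
where $\Lambda=\Lambda(n)$ is large, and then to a quadratic form associated with the linearized flow. Two further ideas are borrowed. A Poincar\'e type inequality is derived from Simons' identity, as in \cite{Hu}. The product $F\tr W^{-1}$ is integrated, and its gradient terms are controlled by the Codazzi equations, as in the recent entropy of Luo, Wei, Zhang and Zhou \cite{LWZZ} for the $\sigma_k$-flow, $2\leq k\leq n-1$; see also \cite{A2}. Their entropy contains the power $(n-k)/(k-1)$ of this product, which is not defined for $k=1$. The exponential takes its place here, and yields a dissipation strong enough to absorb the anisotropy on arbitrarily eccentric hypersurfaces.

In Section 2 we derive the evolution equations and the basic existence theory for a general $a$. Section 3 treats small anisotropies. The rigidity of pinched ancient solutions and the convergence of all strictly convex solutions are stated in Theorem \ref{main}. They are deduced in \S3.1 from an integral estimate, which is proved in \S3.2. In Section 4 we consider smooth Wulff shapes close to a cube, and give in Theorem \ref{counter} convex solutions which start arbitrarily close to the Wulff shape and do not converge to it. We do not determine the optimal $\varepsilon_0$, nor the asymptotic profile of these examples.

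\section{Convex solutions with general anisotropy}

We first fix the notation. All hypersurfaces are smooth, closed and strictly convex, with principal curvatures $0<\lambda_1\leq\dots\leq\lambda_n$. We set $H=\tr W$ and $K=\det W$. The enclosed body is $\Omega$, and its inner and outer radii are $\rho_-$ and $\rho_+$. We use the Gauss map to regard all quantities as functions on $\Sn$, whose measure is $d\sigma$, with total mass $\omega_n$. If $u$ is the support function, then
\[
B:=W^{-1}=\D^2u+uI,\qquad d\mu=\det B\,d\sigma,
\]
and \eqref{flow} becomes $\partial_tu=-F$. We write
\[
S=\tr B,\qquad P=FS,\qquad \varepsilon=\max_{\Sn}\big(|a-I|+|\D a|+|\D^2a|\big).
\]
Notice that $HS\geq n^2$. By the Codazzi equations, $B_{ijk}=\D_iB_{jk}$ is totally symmetric. Commuting derivatives gives Simons' identity in the form
\begin{equation}\label{simons}
\bar\Delta B=\D^2S+nB-SI.
\end{equation}
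The gradient and the divergence on the hypersurface are $\nabla\phi=W\D\phi$ and $\dv V=W^{ij}\D_iV_j$. Unless otherwise stated, $c$ and $C$ denote positive constants depending only on $n$, which can change from line to line.

\subsection{Evolution equations}

Consider the symmetric trace free matrices $T_i=\D_iB-(\D_i\log S)B$, with entries $T_{ijk}$. The gradient terms will be measured by
\[
\Gamma=H\,(W^2)^{il}\tr(T_iWT_l)=H\sum_{i,j,k}\lambda_i^2\lambda_jT_{ijk}^2,
\]
where the second expression refers to an orthonormal basis diagonalizing $W$.

\begin{lem}\label{grad}
Each of the quantities
\[
|\nabla\log S|,\quad |\D W|,\quad |\D H|,\quad |\nabla\log H|,\quad S^{-1}|\D\log\det B|,\quad S^{-2}|\D S|
\]
is bounded by $C\sqrt\Gamma$.
\end{lem}

\begin{proof}
We do not sum over repeated indices in this proof. Since $\lambda_j\leq H$, we have $\lambda_i\lambda_j|T_{ijk}|\leq\sqrt\Gamma$ for all $i,j,k$. Given $i$, choose $j\neq i$. The symmetry of $B_{ijk}$ gives $T_{jij}-T_{ijj}=\lambda_j^{-1}\D_i\log S$. Multiplying by $\lambda_i\lambda_j$, we find $|\nabla_i\log S|\leq2\sqrt\Gamma$. Consequently
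\[
|\D_kW_{ij}|=\lambda_i\lambda_j|B_{ijk}|=|\lambda_i\lambda_jT_{ijk}+\delta_{jk}\nabla_i\log S|\leq3\sqrt\Gamma .
\]
The other bounds follow from $\lambda_i\leq H$, $\lambda_i^{-1}\leq S$ and $\D_k\log\det B=\sum_i\lambda_iB_{iik}$.
\end{proof}

Let $b=WaW$ and $\cL=b^{ij}\D_i\D_j$. We set
\[
G=b^{il}\tr(T_iWT_l),\qquad E=-2\sum_k\tr(\D_ka\,\D_kW)-\tr(W\bar\Delta a).
\]
If $a\geq a_0I$ with $a_0>0$, then $F\geq a_0H$. Moreover $G\geq a_0\Gamma/H$, because $\lambda_i\lambda_l\tr(T_iWT_l)$ is a Gram matrix. Together with Lemma \ref{grad}, this shows that
\begin{equation}\label{GE}
FG\geq a_0^2\,\Gamma,\qquad |E|\leq C\varepsilon\big(H+\sqrt\Gamma\big).
\end{equation}

\begin{lem}\label{evol}
Along the flow,
\begin{align}
(\partial_t-\cL)F&=F\tr b,\label{evF}\\
(\partial_t-\cL)P&=-2FG-2a(\nabla P,\nabla\log S)+FE.\label{evP}
\end{align}
In addition, there is a vector field $Z$ with $|Z|\leq C\varepsilon H$ such that, for every smooth function $\phi$,
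\begin{equation}\label{evint}
\frac{d}{dt}\int\phi\,d\mu=\int\big((\partial_t-\cL)\phi-\langle Z,\nabla\phi\rangle-FH\phi\big)\,d\mu .
\end{equation}
\end{lem}

\begin{proof}
We have $\partial_tB=-\D^2F-FI$ and $\partial_tF=-\tr(b\,\partial_tB)$, which proves \eqref{evF}. Differentiating $F=\tr(aB^{-1})$ twice and using the symmetry of $B_{ijk}$, we obtain
\[
\bar\Delta F=-E+2b^{il}\tr(\D_iB\,W\,\D_lB)-\tr(b\,\bar\Delta B).
\]
Since $\tr T_i=0$, we have $\tr(\D_iB\,W\,\D_lB)=\tr(T_iWT_l)+\D_iS\,\D_lS/S$. By \eqref{simons} and $\tr(bB)=F$, it follows that
\begin{equation}\label{lapF}
\bar\Delta F+nF=-\cL S+S\tr b+2G+\frac2Sa(\nabla S,\nabla S)-E.
\end{equation}
The left-hand side equals $-\partial_tS$. Now \eqref{evP} follows from \eqref{evF} and the product rule.

Next, the identity $\D_lF=\tr(W\D_la)-b^{ij}B_{ijl}$ gives
\begin{equation}\label{divform}
\dv(a\nabla\phi)=\cL\phi+\langle\D F+Z,\nabla\phi\rangle,\qquad Z_l=W^{ij}\D_ia_{jl}-\tr(W\D_la).
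\end{equation}
We also have $\partial_t\,d\mu=-(\dv\D F+FH)\,d\mu$. Hence the left-hand side of \eqref{evint} is the integral of $\partial_t\phi+\langle\D F,\nabla\phi\rangle-FH\phi$, and we conclude by subtracting the integral of \eqref{divform}.
\end{proof}

\subsection{Existence and regularity}

We will use the following standard facts, for which $\varepsilon$ need not be small.

\begin{lem}\label{reg}
{\rm(i)} Suppose that, for $t\in[t_0-r^2,t_0]$, the body $\Omega_t$ lies between the balls with center $q$ and radii $r/k$ and $kr$. Then the radial function of $r^{-1}(M_{t_0}-q)$ is bounded in $C^{2,\beta}(\Sn)$, where $\beta>0$ and the bound depend only on $n$, $k$, $a_0$ and $\|a\|_{C^1}$. Its higher derivatives are bounded in terms of these data and higher norms of $a$.

{\rm(ii)} Every initial hypersurface has a unique maximal strictly convex evolution. It is defined up to a finite time $T$, and $\rho_-(t)\to0$ as $t\to T$.
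\end{lem}

\begin{proof}
For (i), take $r=1$ and $q=0$. By convexity, $M_t$ is covered by graphs over fixed discs of radius $1/(2k)$, with bounded gradient. These solve an equation $w_t=A^{ij}(Dw)D_{ij}w$, where $A$ is smooth and positive definite. For such equations, a gradient bound implies an interior H\"older estimate on $Dw$ which depends only on the ellipticity and the $C^1$ norm of $A$, see \cite[Chapter XII]{L}. Schauder theory \cite[Chapter IV]{L} gives the remaining estimates.

For (ii), short time existence and uniqueness follow from parabolicity, and $T<\infty$ by comparison with a shrinking ball. By \eqref{evF}, $\min F$ is nondecreasing. By \eqref{GE} and \eqref{evP}, we have $\partial_tP\leq C(a)H^2$ at a spatial maximum of $P$. Thus $S=P/F$ stays bounded as long as $H$ does. If $\rho_-$ did not tend to zero, the nested bodies $\Omega_t$ would contain a fixed ball. Then (i) would bound the curvature and its derivatives up to time $T$, and the solution could be continued.
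\end{proof}

\section{Flows with small anisotropy}

\subsection{Rigidity and convergence}

Our main result is the following.

\begin{thm}\label{main}
For every $n\geq2$ there is $\varepsilon_0(n)>0$ with the following property. If $\varepsilon\leq\varepsilon_0$, there exists a smooth strictly convex body $\Omega_a$ such that $\sqrt{-2nt}\,\partial\Omega_a$ solves \eqref{flow}, and:
\begin{enumerate}
\item Every closed strictly convex ancient solution satisfying
\[
\liminf_{t\to-\infty}\,\max_{M_t}\frac{\lambda_n}{\lambda_1}<\infty
\]
coincides with this one, up to a translation in space and time.
\item Every closed strictly convex solution shrinks to a point $p$ at a finite time $T$, and $(M_t-p)/\sqrt{2n(T-t)}$ converges to $\partial\Omega_a$ in $C^\infty$ as $t\to T$.
\end{enumerate}
For the anisotropic mean curvature flow with mobility $m=\gamma$, the body $\Omega_a$ is the Wulff shape.
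\end{thm}

For a constant $\Lambda\geq1$, we define
\[
\Phi=e^{\Lambda(P-n^2)}\Big(\frac Fn\Big)^n,\qquad \cE=\frac1{\omega_n}\int\Phi\,d\mu .
\]
When $a=I$, we have $\cE\geq1$, with equality on spheres. The theorem rests on the next estimate, in which no pinching is assumed.

\begin{prop}\label{key}
There are positive constants $\Lambda,\varepsilon_1,c_0,C_0$, depending only on $n$, such that every strictly convex solution of \eqref{flow} with $\varepsilon\leq\varepsilon_1$ satisfies
\[
\frac{d\cE}{dt}\leq-\frac{c_0}{\rho_+^2}\big(\cE-1-C_0\varepsilon\big).
\]
\end{prop}

We postpone the proof to \S3.2 and first derive the theorem. We need two lemmas. The first one turns a bound on $\cE$ into information on the shape. Since $F\geq(1-\varepsilon)H$ and $P\geq(1-\varepsilon)n^2$, we have
\begin{equation}\label{JE}
J:=\frac1{\omega_n}\int\Big(\frac Hn\Big)^nd\mu\leq(1+C\varepsilon)\,\cE .
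\end{equation}

\begin{lem}\label{shape}
The ratio $\rho_+/\rho_-$ is bounded in terms of $n$ and an upper bound for $J$. For every $\eta>0$ there is $\delta>0$ such that $J\leq1+\delta$ implies $\rho_+\leq(1+\eta)\rho_-$.
\end{lem}

\begin{proof}
Take the origin in $\Omega$, so that $0\leq u\leq2\rho_+$. Since $\Omega$ contains a segment of length $\rho_+$, the average $\bar u$ of $u$ over $\Sn$ satisfies $\bar u\geq c\rho_+$. By the Maclaurin and H\"older inequalities,
\begin{equation}\label{width}
\bar u=\frac1{n\omega_n}\int SK\,d\mu\leq\frac1{\omega_n}\int\Big(\frac Hn\Big)^{n-1}d\mu\leq J^{\frac{n-1}n}\Big(\frac{|M|}{\omega_n}\Big)^{\frac1n}.
\end{equation}
Minkowski's formulas $n|M|=\int uH\,d\mu$ and $(n+1)|\Omega|=\int u\,d\mu$ give
\[
|M|\leq CJ^{\frac1n}\Big(\int u^{\frac n{n-1}}d\mu\Big)^{\frac{n-1}n}\leq CJ^{\frac1n}\rho_+^{\frac1n}|\Omega|^{\frac{n-1}n}.
\]
Thus an upper bound on $J$ gives a lower bound on $|\Omega|/\rho_+^{n+1}$. The first assertion follows from $|\Omega|\leq\rho_-|M|\leq\omega_n\rho_-\rho_+^n$.

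For the second one, consider a sequence with $\bar u=1$ and $\limsup J\leq1$. By \eqref{width}, any Hausdorff limit is a convex body with interior points, $\bar u=1$ and $|M|\geq\omega_n$. This is the equality case of the inequality $|M|\leq\omega_n\bar u^n$, which for $n\geq2$ occurs only for balls \cite[Chapter 7]{Sch}.
\end{proof}

The second lemma applies the same backward argument to the linearized flow. Norms and scalar products are those of $L^2(\Sn)$.

\begin{lem}\label{linear}
There is $\eta_0(n)>0$ such that the following holds. Let $v$ be a smooth solution, bounded in $C^1(\Sn)$, of
\begin{equation}\label{lin}
\partial_\tau v=b^{ij}(\D_i\D_jv+v\delta_{ij})+nv,\qquad |b-I|\leq\eta_0.
\end{equation}
If $v$ is defined for $\tau\geq\tau_0$, then $e^{2\tau}\int_\tau^\infty\|v\|^2$ is bounded as $\tau\to\infty$. If $v$ is defined for all $\tau\in\R$, then $v\equiv0$.
\end{lem}

\begin{proof}
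The eigenvalues of $\mathcal A=\bar\Delta+2n$ are $2n-\ell(\ell+n-1)$ for $\ell=0,1,\dots$, and all have absolute value at least $2$. Hence $\|v\|\leq\frac12\|\mathcal Av\|$ and $\|v\|_{H^2}\leq C\|\mathcal Av\|$. For small $\eta_0$ we can therefore write $\partial_\tau v=\mathcal Av+g$, with $\|g\|\leq\frac12\|\mathcal Av\|$. The bounded function $Q=-\langle\mathcal Av,v\rangle$ satisfies
\[
Q'\leq-\|\mathcal Av\|^2\leq-2|Q|.
\]
If $Q$ were negative at some time, it would be unbounded as $\tau\to\infty$. So $Q\geq0$, the function $e^{2\tau}Q$ is nonincreasing, and $\int_\tau^\infty\|\mathcal Av\|^2\leq Q(\tau)$. This proves the first claim. If $v$ is defined on $\R$, boundedness as $\tau\to-\infty$ forces $Q\equiv0$, and so $v\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider a solution as in 1.\ or 2., extended to its maximal time $T$, and let $R=\sqrt{2n(T-t)}$. On a sphere of radius $r$, the speed lies between $(1-\varepsilon)n/r$ and $(1+\varepsilon)n/r$. Comparison with shrinking balls and Lemma \ref{reg}(ii) give
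\begin{equation}\label{radii}
\rho_-^2\leq(1+\varepsilon)R^2,\qquad\rho_+^2\geq(1-\varepsilon)R^2 .
\end{equation}

By Proposition \ref{key}, the function $y=(\cE-1-C_0\varepsilon)_+$ is nonincreasing. In case 1., we have $\Phi\leq C'K$ along a sequence of times tending to $-\infty$, where $C'$ depends on the pinching constant. Thus in both cases $\cE$ is bounded on the whole interval of existence. By \eqref{JE}, Lemma \ref{shape} and \eqref{radii}, the ratio $\rho_+/R$ is bounded. In particular, the solution shrinks to a point $p$. Using the proposition again, we find $\kappa>0$, depending on the solution, such that
\[
y(t)\leq y(t_0)\Big(\frac{T-t}{T-t_0}\Big)^{\kappa},\qquad t_0<t<T.
\]
In case 1., letting $t_0\to-\infty$ shows that $y\equiv0$. In case 2., $y(t)\to0$ as $t\to T$. Therefore
\begin{equation}\label{trap}
\cE\leq1+2C_0\varepsilon_0
\end{equation}
for all $t$ in case 1., and for $t$ close to $T$ in case 2. From now on we only consider such times. The constants in \eqref{trap} no longer depend on the solution.

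Let $o(1)$ denote quantities which tend to zero with $\varepsilon_0$, at a rate depending only on $n$. By \eqref{trap}, Lemma \ref{shape} and \eqref{radii}, we have $\rho_\pm=(1+o(1))R$. Shrinking the circumscribed ball as a barrier, we see that its center is within distance $(\rho_+^2-(1-\varepsilon)R^2)^{1/2}=o(1)R$ of $p$. It follows that the rescaled support function
\[
\tilde u(z,\tau)=\frac{u(z,t)-\langle p,z\rangle}R,\qquad\tau=-\frac1{2n}\log(T-t),
\]
satisfies $|\tilde u-1|=o(1)$. Lemma \ref{reg}(i) and interpolation then give $|\tilde B-I|=o(1)$, together with bounds on all derivatives of $\tilde u$. This holds for all $\tau\in\R$ in case 1., and for large $\tau$ in case 2.

The rescaled flow is
\begin{equation}\label{resc}
\partial_\tau\tilde u=n\tilde u-\tr(a\tilde B^{-1}).
\end{equation}
Hence $v=\partial_\tau\tilde u$ solves \eqref{lin} with $b=\tilde B^{-1}a\tilde B^{-1}$, provided that $\varepsilon_0$ is small. In case 1., Lemma \ref{linear} shows that $\tilde u$ is stationary. In case 2., it shows that $\tilde u$ converges in $L^2$, and by interpolation in $C^\infty$, to a stationary solution.

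All stationary solutions obtained in this way satisfy $|\tilde B-I|=o(1)$. The difference of two of them solves \eqref{lin} with
\begin{equation}\label{bdiff}
b=\int_0^1B_s^{-1}aB_s^{-1}\,ds,\qquad B_s=s\tilde B_1+(1-s)\tilde B_2,
\end{equation}
and so it vanishes by Lemma \ref{linear}. They therefore define a single body $\Omega_a$, and 1.\ and 2.\ follow. Finally, when $m=\gamma$, we apply 1.\ to the solution $\sqrt{-2nt}\,\partial\cW$ and obtain $\Omega_a=\cW$.
\end{proof}

\begin{rmk}
The hypothesis holds when $\|\gamma-1\|_{C^4}+\|m-1\|_{C^2}$ is small, with no symmetry assumption. For $m=\gamma$, the velocity can be written, up to tangential terms, as $-(\dv\xi)\,\xi$, where $\xi$ is the point of $\partial\cW$ with normal $\nu$. This expression is covariant under linear maps. Hence Theorem \ref{main} also holds for all Wulff shapes in a $C^4$ neighbourhood of any centered ellipsoid.
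\end{rmk}

\subsection{The integral estimate}

We now prove Proposition \ref{key}. We assume that $\varepsilon\leq1/4$, and decrease it further when needed. The distance from an umbilical point will be measured by
\[
\theta=|W|^2-\frac{nH}S .
\]
From $HS\geq n^2$ and $n|W|^2\geq H^2$ we get
\begin{equation}\label{theta}
\theta\geq|W|^2-\frac{H^2}n\geq0,\qquad\theta\geq\frac{H^2}n\Big(1-\frac{n^2}{HS}\Big).
\end{equation}
In particular, $\theta$ is comparable to $H^2$ when $HS$ is large. The next lemma shows that $\Gamma$ controls $\theta$ in an integral sense, with constants that do not degenerate as $\lambda_1/H\to0$.

\begin{lem}\label{poinc}
For any smooth function $f$,
\[
\int\theta\,e^fd\mu\leq C\int\big(\Gamma+\sqrt\Gamma\,|\nabla f|\big)e^fd\mu .
\]
\end{lem}

\begin{proof}
The identities \eqref{lapF} and \eqref{divform} hold on any strictly convex hypersurface and for any $a$. We use them with $a=I$, and write $\cL_0=(W^2)^{ij}\D_i\D_j$. The first one gives
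\[
\theta=\frac{\bar\Delta H+\cL_0S}S-\frac{2\Gamma}{HS}-2|\nabla\log S|^2\leq\frac{\bar\Delta H}S+\cL_0\log S .
\]
Let $Y=S^{-1}B\D H+\nabla\log S$. By the second one and the definition of $\dv$,
\[
\dv Y=\frac{\bar\Delta H}S+\cL_0\log S+\Big\langle\D H,\ \frac{\D\log\det B}S-\frac{\D S}{S^2}+\nabla\log S\Big\rangle .
\]
Lemma \ref{grad} and $B\leq SI$ now imply that $\theta\leq\dv Y+C\Gamma$ and $|Y|\leq C\sqrt\Gamma$. It remains to multiply by $e^f$ and integrate by parts.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $f=\log\Phi$, which equals $\Lambda P+n\log F$ up to a constant. We set
\[
\cD=\int\big(\Gamma+|\nabla f|^2+\theta\big)\Phi\,d\mu,\qquad N=\int H^2\Phi\,d\mu .
\]
We first estimate $d\cE/dt$ in terms of $\cD$ and $N$, and then compare $\cE$ and $N$ with $\cD$.

\medskip\noindent\emph{Step 1: choice of $\Lambda$.} In this step the constants do not depend on $\Lambda$. By Lemma \ref{grad},
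\[
|\nabla\log F|\leq C|\D F|\leq C(\sqrt\Gamma+\varepsilon H),\qquad\Lambda|\nabla P|\leq|\nabla f|+C(\sqrt\Gamma+\varepsilon H).
\]
For small $\varepsilon$, \eqref{GE} with $a_0=1-\varepsilon$ gives $-2FG+FE\leq-\Gamma+C\varepsilon H^2$. Therefore \eqref{evF} and \eqref{evP} imply
\begin{align*}
(\partial_t-\cL)f&=\Lambda(\partial_t-\cL)P+n\tr b+n\,a(\nabla\log F,\nabla\log F)\\
&\leq-(\Lambda-C)\Gamma+C\sqrt\Gamma\,|\nabla f|+n\tr b+C\Lambda\varepsilon H^2 .
\end{align*}
By \eqref{theta}, we also have $n\tr b-FH\leq n\theta+C\varepsilon H^2$. We insert these bounds in \eqref{evint} and use Young's inequality, to obtain
\begin{align*}
\omega_n\frac{d\cE}{dt}&=\int\big((\partial_t-\cL)f-a(\nabla f,\nabla f)-\langle Z,\nabla f\rangle-FH\big)\Phi\,d\mu\\
&\leq\int\Big(-(\Lambda-C)\Gamma-\frac12|\nabla f|^2+n\theta\Big)\Phi\,d\mu+C\Lambda\varepsilon N .
\end{align*}
Lemma \ref{poinc} gives $(n+1)\int\theta\Phi\,d\mu\leq\int(\frac14|\nabla f|^2+C\Gamma)\Phi\,d\mu$. Hence we can fix $\Lambda=\Lambda(n)$ so large that
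\begin{equation}\label{step1}
\frac{d\cE}{dt}\leq-c\,\cD+C\varepsilon N .
\end{equation}

\medskip\noindent\emph{Step 2: an estimate for $\cE$.} We work at a fixed time, write $\rho=\rho_+$, and take the origin in $\Omega_t$. Then $0\leq u\leq2\rho$, $|\D u|\leq2\rho$ and $\bar u\geq c\rho$. Since $\dv\D u=n-uH$, every smooth function $\psi$ satisfies
\begin{equation}\label{mink}
\int(n-uH)\psi\,d\mu=-\int\langle\D u,\nabla\psi\rangle\,d\mu .
\end{equation}

We observe that $K\leq(H/n)^n\leq C\Phi$ everywhere. At the points where $HS\geq n^2+1$, we have $H^2\leq C\theta$ by \eqref{theta}. At the remaining points we use $K\geq(n/S)^n$ and \eqref{theta}, to find
\[
\frac\Phi K\leq e^{\Lambda((1+\varepsilon)HS-n^2)}(1+\varepsilon)^n\Big(\frac{HS}{n^2}\Big)^n\leq1+C\varepsilon+C\frac\theta{H^2}\leq C.
\]
It follows that, on the whole hypersurface,
\begin{equation}\label{point}
\Phi\leq(1+C\varepsilon)K+C\frac\theta{H^2}\Phi,\qquad H^2\Phi\leq C\theta\Phi+CH^2K .
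\end{equation}

The first inequality is not useful where $H$ is small, so we treat this region separately. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Take $\psi=\chi(\rho H)^2\Phi$ in \eqref{mink}. On its support, $n-uH\geq1$. By Lemma \ref{grad},
\[
\int\psi\,d\mu\leq C\rho\int\chi(\rho H)\big(|\nabla f|+|\nabla\log H|\big)\Phi\,d\mu\leq C\rho\,\cD^{1/2}\Big(\int\psi\,d\mu\Big)^{1/2}.
\]
Thus the integral of $\Phi$ over $\{\rho H\leq\frac14\}$ is at most $C\rho^2\cD$. On the complement we use \eqref{point} and $H^{-2}\leq16\rho^2$. Since $\int K\,d\mu=\omega_n$, we conclude that
\begin{equation}\label{step2}
\cE\leq1+C\varepsilon+C\rho^2\cD .
\end{equation}

\medskip\noindent\emph{Step 3: an estimate for $N$.} Recall that $K\,d\mu=d\sigma$. By \eqref{point}, we have $N\leq C\cD+C\int H^2d\sigma$. Let $\bar H$ be the average of $H$ over $\Sn$. The Poincar\'e inequality on the sphere, Lemma \ref{grad} and $K\leq C\Phi$ give
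\[
\int(H-\bar H)^2d\sigma\leq C\int|\D H|^2d\sigma\leq C\cD .
\]
Using $\bar u\geq c\rho$ and $0\leq u\leq2\rho$, we deduce
\[
c\rho\bar H^2\leq\int u\bar H^2d\sigma\leq2\int uH^2d\sigma+C\rho\cD .
\]
Therefore
\[
N\leq C\cD+\frac C\rho\int uH^2\Phi\,d\mu .
\]
We now take $\psi=H\Phi$ in \eqref{mink}, which gives
\[
\int uH^2\Phi\,d\mu=n\int H\Phi\,d\mu+\int\langle\D u,\nabla(H\Phi)\rangle\,d\mu\leq CN^{1/2}\big(\cE^{1/2}+\rho\,\cD^{1/2}\big).
\]
By Young's inequality and \eqref{step2}, we obtain
\begin{equation}\label{step3}
N\leq C\big(\cD+\rho^{-2}\cE\big)\leq C\big(\cD+\rho^{-2}\big).
\end{equation}

For $\varepsilon$ small depending only on $n$, \eqref{step1} and \eqref{step3} yield $d\cE/dt\leq-c\,\cD+C\varepsilon\rho^{-2}$. Bounding $\cD$ from below by \eqref{step2} completes the proof.
\end{proof}

\section{Flows with large anisotropy}

We now show that some restriction on the anisotropy is necessary, even for symmetric surface tensions and the natural mobility. The example is a smooth counterpart of the crystalline instability in \cite{PP}. The operator appearing below is a form of Hilbert's operator from Brunn--Minkowski theory, whose spectrum for the cube was studied by Kolesnikov and Milman \cite{KM}.

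For $\delta>0$ and $i=1,\dots,n+1$, let $E_i$ be the ellipsoid with support function $\gamma_i(z)=(z_i^2+\delta^2|z|^2)^{1/2}$. We consider the Wulff shape $\cW=E_1+\dots+E_{n+1}$, with support function $\gamma=\sum_i\gamma_i$. It is smooth, strictly convex and invariant under permutations and sign changes of the coordinates. As $\delta\to0$, it converges to the cube $[-1,1]^{n+1}$. We set $A=\D^2\gamma+\gamma I$ and $a=\gamma A$.

\begin{thm}\label{counter}
Let $n\geq2$ and let $\delta$ be sufficiently small. For any $s>0$, consider the solution of \eqref{flow} with $\Omega_0=\cW+sE_1$. Then no family of translations and dilations of $\Omega_t$ converges to $\cW$ in the Hausdorff distance as $t\to T$.
\end{thm}

\begin{proof}
Let $\varrho=\gamma^{-1}\det A$ and $\mathsf C=(\det A)A^{-1}$. The tensor $\mathsf C$ is divergence free on $\Sn$. We introduce the quadratic form
\[
q(\phi)=\int\big((\tr\mathsf C+n\varrho)\phi^2-\mathsf C(\D\phi,\D\phi)\big)\,d\sigma
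\]
and the open set $U=\{|z_1|>|z_2|\}\subset\Sn$.

We claim that, for small $\delta$, there is $\phi\in C_c^\infty(U)$ with $q(\phi)>0$. Let $\psi=\gamma_1-\gamma_2$. For $|r|<1$, let $V(r)$ be the volume of the body $(1+r)E_1+(1-r)E_2+\sum_{i\geq3}E_i$, whose support function is $\gamma+r\psi$. We have $V'(r)=\int\psi\det\big(A+r(\D^2\psi+\psi I)\big)\,d\sigma$, and therefore
\[
q(\psi)=V''(0)+n\int\frac{\psi^2}\gamma\det A\,d\sigma .
\]
As $\delta\to0$, the polynomial $V$ converges to $2^{n+1}(1-r^2)$. The area measure $\det A\,d\sigma$ converges weakly to that of the cube, which has mass $2^n$ at each point $\pm e_i$. Hence $q(\psi)\to-2^{n+2}+n2^{n+2}>0$. Now $\psi$ is positive exactly on $U$, and it changes sign under the reflection $\mathcal R$ which exchanges $z_1$ and $z_2$. Thus $\psi_+\in H_0^1(U)$ and $q(\psi_+)=q(\psi)/2>0$. The claim follows by approximation.

Suppose that the theorem is false. By uniqueness, $\Omega_t$ is invariant under sign changes of the coordinates, so no translations are needed. Comparison with the solutions $\sqrt{2n(t_1-t)}\,\partial\cW$ shows that the dilation factor is asymptotic to $1/\sqrt{2n(T-t)}$. Therefore the solution $\tilde u$ of \eqref{resc}, defined with $p=0$, converges uniformly to $\gamma$. By Lemma \ref{reg}(i), the convergence is smooth.

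The function $\tilde u\circ\mathcal R$ also solves \eqref{resc}. Hence the difference $v=\tilde u-\tilde u\circ\mathcal R$ satisfies the equation in \eqref{lin}, with $b$ as in \eqref{bdiff}, and $b\to\gamma A^{-1}$ smoothly as $\tau\to\infty$. By the symmetries of $\Omega_t$, the function $v$ vanishes on $\partial U$. Initially it is a positive multiple of $\psi$, so the maximum principle shows that $v>0$ in $U$ for all times. We write its equation as
\[
\varrho\,\partial_\tau v=\D_i(\mathsf C_\tau^{ij}\D_jv)+\langle\zeta,\D v\rangle+(\tr\mathsf C_\tau+n\varrho)v,
\]
where $\mathsf C_\tau=\varrho b\to\mathsf C$ and $\zeta_j=-\D_i\mathsf C_\tau^{ij}\to0$. Let $\phi$ be as in the claim and put $X=\D\phi-\frac12\phi\,\mathsf C_\tau^{-1}\zeta$. Multiplying by $\phi^2/v$, integrating by parts and completing the square, we find
\[
\frac d{d\tau}\int\varrho\,\phi^2\log v\,d\sigma\geq\int\big((\tr\mathsf C_\tau+n\varrho)\phi^2-\mathsf C_\tau(X,X)\big)\,d\sigma .
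\]
The right-hand side tends to $q(\phi)>0$ as $\tau\to\infty$. This is impossible, because $v$ is bounded from above.
\end{proof}

\begin{rmk}
The limiting value $(n-1)2^{n+2}$ of $q(\psi)$ vanishes for $n=1$, in agreement with Gage's theorem \cite{Ga}. The instability is thus specific to dimensions $n\geq2$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{A1} B.~Andrews. Volume-preserving anisotropic mean curvature flow. \emph{Indiana Univ. Math. J.} 50 (2001), 783--827.

\bibitem{A2} B.~Andrews. Pinching estimates and motion of hypersurfaces by curvature functions. \emph{J. Reine Angew. Math.} 608 (2007), 17--33.

\bibitem{CC} V.~Caselles and A.~Chambolle. Anisotropic curvature-driven flow of convex sets. \emph{Nonlinear Anal.} 65 (2006), 1547--1577.

\bibitem{CZ} K.-S.~Chou and X.-P.~Zhu. Anisotropic flows for convex plane curves. \emph{Duke Math. J.} 97 (1999), 579--619.

\bibitem{Ga} M.~Gage. Evolving plane curves by curvature in relative geometries. \emph{Duke Math. J.} 72 (1993), 441--466.

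\bibitem{GL} M.~Gage and Y.~Li. Evolving plane curves by curvature in relative geometries II. \emph{Duke Math. J.} 75 (1994), 79--98.

\bibitem{HH} R.~Haslhofer and O.~Hershkovits. Ancient solutions of the mean curvature flow. \emph{Comm. Anal. Geom.} 24 (2016), 593--604.

\bibitem{Hu} G.~Huisken. Flow by mean curvature of convex surfaces into spheres. \emph{J. Differential Geom.} 20 (1984), 237--266.

\bibitem{HS} G.~Huisken and C.~Sinestrari. Convex ancient solutions of the mean curvature flow. \emph{J. Differential Geom.} 101 (2015), 267--287.

\bibitem{KM} A.~V.~Kolesnikov and E.~Milman. Local $L^p$-Brunn--Minkowski inequalities for $p<1$. \emph{Mem. Amer. Math. Soc.} 277 (2022).

\bibitem{L} G.~M.~Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{LWZZ} T.~Luo, Y.~Wei, R.~Zhang and R.~Zhou. Entropy and round-point convergence for the $\sigma_k$-curvature flow. arXiv:2611.03249 (2026).

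\bibitem{PP} M.~Paolini and F.~Pasquarelli. Unstable crystalline Wulff shapes in 3D. In \emph{Variational Methods for Discontinuous Structures}, Birkh\"auser, 2002, 141--153.

\bibitem{RS} S.~Risa and C.~Sinestrari. Ancient solutions of geometric flows with curvature pinching. arXiv:1710.00361 (2017).

\bibitem{Sch} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition. Cambridge University Press, 2014.

\bibitem{Y} H.~Yagisita. Non-uniqueness of self-similar shrinking curves for an anisotropic curvature flow. \emph{Calc. Var. Partial Differential Equations} 26 (2006), 49--55.

\end{thebibliography}
\end{document}
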